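\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\cC{\mathcal{C}}
\def\ud{\mathrm{d}}
\def\st{\ :\ }
\DeclareMathOperator{\Cdim}{Confdim}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\lev}{lev}

\begin{document}

\title[Exterior conditions and conformal dimension]{Neumann exterior conditions on hyperbolic graphs and the monotonicity of the conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that if a hyperbolic group $H$ coarsely embeds into a hyperbolic group $G$, then the Ahlfors regular conformal dimension of $\partial H$ is at most that of $\partial G$. This applies to every hyperbolic subgroup, whether quasiconvex or not. The proof uses the graph $p$-Laplace operator on a finite set of vertices with Neumann exterior conditions, that is, the $j$-subgradient of the $p$-energy of the whole graph. Let $Q$ be the conformal dimension of the boundary. We show that for $1\le p\le Q$ there are sets of every cardinality $n$ on which this operator has a spectral gap bounded away from zero, while for $p>Q$ the gap is always $O(1/n)$. We draw two further consequences. First, the $L^p$-Poincar\'e profile of a non-elementary hyperbolic group is that of a tree if and only if $p>Q$, so that its critical exponent equals $\max\{Q,1\}$. Second, the Poincar\'e series of every isometric action of such a group on a CAT$(-1)$ space diverges at $Q$. The results on embeddings, gaps and profiles hold more generally for hyperbolic graphs over compact, doubling, uniformly perfect metric spaces.
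\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We consider the nonlinear eigenvalue problem
\begin{equation}\label{eq.problem}
\begin{cases}
\displaystyle \sum_{y\in\hat\Omega,\ y\sim x}|\hat u(x)-\hat u(y)|^{p-2}(\hat u(x)-\hat u(y))=\lambda\,|\hat u(x)|^{p-2}\hat u(x) & \quad x\in\Omega,\\[5mm]
\displaystyle \sum_{y\in\hat\Omega,\ y\sim x}|\hat u(x)-\hat u(y)|^{p-2}(\hat u(x)-\hat u(y))=0 & \quad x\in\hat\Omega\setminus\Omega .
\end{cases}
\end{equation}
Here, $\hat\Omega$ is a set of vertices of a connected graph $X$ of bounded degree, $\Omega\subseteq\hat\Omega$ is finite, and $y\sim x$ means that $x$ and $y$ are adjacent. The second line is a discrete form of the Neumann exterior condition of Dipierro, Ros-Oton \& Valdinoci \cite{DRV}. We write $\lambda_p(\Omega,\hat\Omega)$ for the spectral gap of \eqref{eq.problem}. Its variational definition is given in Section \ref{sec.gap} and makes sense for all $p\in[1,\infty[$. We use this gap to answer a question from geometric group theory.

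The (Ahlfors regular) conformal dimension $\Cdim Z$ of a metric space $Z$ is the infimum of all $D$ such that $Z$ is quasisymmetric to an Ahlfors $D$-regular space. It goes back to Pansu \cite{Pa} and, in this form, to Bourdon \& Pajot \cite{BP}. For the boundary $\partial G$ of a hyperbolic group it is a quasi-isometry invariant of $G$; see Bonk \& Kleiner \cite{BoKl} and Mackay \& Tyson \cite{MT} for its role in rigidity and uniformization. A quasi-isometric embedding $H\to G$ of hyperbolic groups induces a quasisymmetric embedding of the boundaries, and therefore
\begin{equation}\label{eq.mono}
\Cdim\partial H\le\Cdim\partial G .
\end{equation}
The inclusion of a subgroup, however, is in general only a coarse embedding. The induced boundary map can then be a space filling curve (Cannon \& Thurston \cite{CT}), and a continuous boundary map need not exist at all (Baker \& Riley \cite{BR}). The question is whether \eqref{eq.mono} remains true for hyperbolic subgroups and, more generally, for coarse embeddings.

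Partial answers come from the Poincar\'e profiles $\Lambda^p_X$ of Hume, Mackay \& Tessera \cite{HMT20}. These generalize the separation profile of Benjamini, Schramm \& Tim\'ar \cite{BST} and are monotone under coarse embeddings. A regular tree of degree at least three has the profile $r^{1-1/p}$, and the critical exponent
\[
p_\Lambda(X):=\inf\{p\ge1\st \Lambda_X^p(r)=O(r^{1-1/p})\}
\]
is again monotone. For a hyperbolic group one has $p_\Lambda(G)\le\max\{\Cdim\partial G,1\}$ (Hume, Mackay \& Tessera \cite{HMT22}). Thus \eqref{eq.mono} essentially reduces to the problem of whether equality always holds.

If the boundary carries an Ahlfors regular metric with a suitable Poincar\'e inequality, as it does for rank one symmetric spaces and Bourdon's buildings, then equality was proved in \cite{HMT20}. If the boundary is the product of a compact Ahlfors regular space with an interval, or if $X$ is quasi-isometric to a Heintze group $\R^N\rtimes_A\R$ with $A$ diagonalizable, then equality was proved by Hume \& Mackay \cite{HM}. They also obtained lower bounds for $p_\Lambda$ from embedded round trees. To our knowledge these are the most general earlier results. Each of them starts from a given, well structured family of curves in the boundary. For an arbitrary hyperbolic group no such family is known which detects the conformal dimension, and the infimum in the definition of $\Cdim$ need not be attained.

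Our purpose is to remove all structural assumptions. As in Chill \& Warma \cite{CW}, we let the energy live on a set $\hat\Omega$ and the norm on a smaller set $\Omega$, the values on $\hat\Omega\setminus\Omega$ being eliminated by minimization. The Poincar\'e profile is built from the numbers $\lambda_p(\Omega,\Omega)$. Allowing $\hat\Omega$ to be much larger than $\Omega$ has the following advantage. We can place $\Omega$ along a single curve, and we can connect each pair of its points by a separate family of curves lying far out in the exterior. These families need not fit together, and their existence follows by counting from the description of the conformal dimension by combinatorial moduli (Carrasco Piaggio \cite{CP}). If $X$ is a Cayley graph of a non-elementary hyperbolic group $G$ and $Q=\Cdim\partial G$, the outcome is the dichotomy
\begin{equation}\label{eq.dichotomy}
\sup_{|\Omega|=n}\lambda_p(\Omega,X)\quad
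\begin{cases}
\ \ge c & \text{if } 1\le p\le Q,\\
\ \le C/n & \text{if } p>Q .
\end{cases}
\end{equation}
The first line is the main new estimate. From it and its proof we obtain \eqref{eq.mono} for all coarse embeddings, the equality $p_\Lambda(G)=\max\{Q,1\}$, and the divergence
\begin{equation}\label{eq.series}
\sum_{g\in G}e^{-Q\,d_Y(y,gy)}=\infty
\end{equation}
for every isometric action of $G$ on a CAT$(-1)$ space $Y$. For convex cocompact actions \eqref{eq.series} is classical (Bourdon \cite{Bo}, Coornaert \cite{Co}). For general Kleinian groups, Kapovich \cite{Ka} bounded the critical exponent from below in terms of a homological dimension.

The article is arranged in the following way. Section \ref{sec.gap} contains the definition of the spectral gap and its behaviour under regular maps. In Section \ref{sec.filling} we recall hyperbolic fillings and combinatorial moduli, and we find annuli whose moduli stay bounded from below over many scales. The two lines of \eqref{eq.dichotomy} are proved in Sections \ref{sec.lower} and \ref{sec.upper} (Theorems \ref{thm.lower} and \ref{thm.upper}). In Section \ref{sec.mono} we deduce \eqref{eq.mono} and \eqref{eq.series}; see Theorem \ref{thm.mono}, Corollary \ref{cor.groups} and Theorem \ref{thm.series}. Section \ref{sec.profile} treats the Poincar\'e profiles (Theorem \ref{thm.profile}), and Section \ref{sec.examples} collects examples and remarks.

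\section{Reduced energies on graphs and their spectral gaps}\label{sec.gap}

All graphs $X$, $X'$ are infinite, connected and of bounded degree. We identify a graph with its set of vertices and write $d_X$ for the graph distance. Throughout, $p\in[1,\infty[$. The letters $c$ and $C$ denote positive constants which may change from line to line. They may depend on $p$ and on the spaces and maps under consideration, but not on the finite sets, levels and functions that we choose.

For $\hat\Omega\subseteq X$ and $\hat u:\hat\Omega\to\R$ we let
\[
\E_{\hat\Omega}(\hat u):=\sum_{\{x,y\}\subseteq\hat\Omega,\ x\sim y}|\hat u(x)-\hat u(y)|^p\in[0,\infty].
\]
Let $\Omega\subseteq\hat\Omega$ be finite with $|\Omega|\ge2$, and let $j(\hat u):=\hat u|_\Omega$. The \emph{reduced energy} of $u:\Omega\to\R$ is
\[
\E^{\Omega}_{\hat\Omega}(u):=\inf_{j(\hat u)=u}\E_{\hat\Omega}(\hat u).
\]
If $p>1$ and $\hat\Omega$ is connected, then the subgradient of $\frac1p\E^\Omega_{\hat\Omega}$ on $\ell^2(\Omega)$ is the $j$-subgradient of $\frac1p\E_{\hat\Omega}$ in the sense of Chill, Hauer \& Kennedy \cite{CHK}. It realizes the left hand side of \eqref{eq.problem}; see \cite[Theorems 3.2 and 3.5, Example 3.11]{CW}. We define its \emph{spectral gap} by
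\[
\lambda_p(\Omega,\hat\Omega):=\inf\left\{\frac{\E^\Omega_{\hat\Omega}(u)}{\min_{a\in\R}\sum_{x\in\Omega}|u(x)-a|^p}\st u:\Omega\to\R\text{ is not constant}\right\}.
\]
In other words, $\lambda_p(\Omega,\hat\Omega)$ is the largest $\lambda$ such that
\begin{equation}\label{eq.gap}
\lambda\,\min_{a\in\R}\sum_{x\in\Omega}|\hat u(x)-a|^p\le\E_{\hat\Omega}(\hat u)\quad\text{for every }\hat u:\hat\Omega\to\R .
\end{equation}
The two extreme choices of $\hat\Omega$ give the functions
\[
\sigma^p_X(n):=\sup_{|\Omega|=n}\lambda_p(\Omega,X)\quad\text{and}\quad
\Lambda^p_X(r):=\sup_{2\le|\Omega|\le r}|\Omega|\,\lambda_p(\Omega,\Omega)^{1/p}\qquad(n,r\ge2).
\]
Up to multiplicative constants, $\Lambda_X^p$ is the \emph{$L^p$-Poincar\'e profile} of \cite{HMT20}.

Following \cite{BST}, we call a map $F:X\to X'$ \emph{regular} if there is an integer $\kappa\ge1$ such that $F$ is $\kappa$-Lipschitz and every vertex has at most $\kappa$ preimages. Coarse embeddings, and in particular quasi-isometries and inclusions of finitely generated subgroups, are regular.

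\begin{lemma}\label{lem.transfer}
The spectral gap has the following properties.
\begin{itemize}
\item[(a)] If $\Omega_1\subseteq\Omega_2\subseteq\hat\Omega_2\subseteq\hat\Omega_1\subseteq X$ and $2\le|\Omega_1|\le|\Omega_2|<\infty$, then
\[
\lambda_p(\Omega_2,\hat\Omega_2)\le\lambda_p(\Omega_1,\hat\Omega_1)\le C.
\]
In particular, $\sigma_X^p$ is bounded and nonincreasing.
\item[(b)] If $F:X\to X'$ is regular with constant $\kappa$, then $\lambda_p(\Omega,X)\le C\lambda_p(F(\Omega),X')$ for every finite $\Omega$ with $|F(\Omega)|\ge2$. In particular,
\begin{equation}\label{eq.transfer}
\sigma_X^p(\kappa n)\le C\,\sigma^p_{X'}(n)\qquad(n\ge2).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(a) The first inequality is read off from \eqref{eq.gap}. For the second one, test \eqref{eq.gap} with the characteristic function of a vertex of $\Omega_1$.

(b) For every edge $\{x,y\}$ of $X$ choose a path of length at most $\kappa$ from $F(x)$ to $F(y)$. An edge of $X'$ lies on this path only if it is within distance $\kappa$ of $F(x)$. It is therefore used a bounded number of times, and H\"older's inequality gives $\E_X(\hat u\circ F)\le C\E_{X'}(\hat u)$ for every $\hat u:X'\to\R$. Since $\sum_{F(\Omega)}|\hat u-a|^p\le\sum_\Omega|\hat u\circ F-a|^p$, the first claim follows from \eqref{eq.gap}. If $|\Omega|=\kappa n$, then $|F(\Omega)|\ge n$, and (a) yields \eqref{eq.transfer}.
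\end{proof}

The corresponding property of the Poincar\'e profile is proved in \cite{HMT20}: if there is a regular map $X\to X'$, then
\begin{equation}\label{eq.transfer.profile}
\Lambda^p_X(r)\le C\Lambda_{X'}^p(Cr)+C\qquad(r\ge2).
\end{equation}

\section{Interlude: Hyperbolic fillings and combinatorial moduli}\label{sec.filling}

We say that a metric space $(Z,d)$ satisfies the \emph{standard conditions} if
\begin{equation}\label{cond.standard}
\begin{cases}
Z\text{ is compact and has diameter }\frac12,\\
Z\text{ is doubling, and}\\
Z\text{ is uniformly perfect.}
\end{cases}
\end{equation}
The value of the diameter is only a normalization. The second condition means that, for some $D>0$, an $r$-separated subset of a ball of radius $R\ge r$ has at most $C(R/r)^D$ points. If $Z$ is Ahlfors $D$-regular, then this holds with the same $D$. The third condition means that there is $\beta\in\,]0,1[$ such that for every $z\in Z$ and $r\in\,]0,1]$ some $z'\in Z$ satisfies $\beta r\le d(z,z')\le r$.

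Put $r_i:=2^{-i}$, and choose sets $Z_0\subseteq Z_1\subseteq\dots\subseteq Z$ such that $Z_i$ is a maximal $r_i$-separated set. The \emph{hyperbolic filling} of $Z$ is the graph with vertex set $X=\bigcup_{i\ge0}X_i$, where $X_i:=Z_i\times\{i\}$. A vertex $v\in X_i$ has \emph{level} $\lev v:=i$. When we apply $d$ to vertices, we mean the distance of the underlying points of $Z$. Two distinct vertices $v$, $v'$ are adjacent if
\[
|\lev v-\lev v'|\le1\quad\text{and}\quad d(v,v')\le8\min\{r_{\lev v},r_{\lev v'}\}.
\]
The degree is bounded because $Z$ is doubling.

For every point or vertex $v$ we fix a vertex $\pi_i(v)\in X_i$ nearest to $v$. Then $d(v,\pi_i(v))<r_i$, and hence $\pi_i(v)\sim\pi_{i+1}(v)$. If $v\in X_i$ and $\ell\le i$, then $v=\pi_i(v),\pi_{i-1}(v),\dots,\pi_\ell(v)$ is a path. This shows that $X$ is connected and that
\begin{equation}\label{eq.distance}
o\in X_\ell,\quad \lev v\ge\ell,\quad d(v,o)\le7r_\ell\qquad\Longrightarrow\qquad d_X(v,o)\le\lev v-\ell+1 .
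\end{equation}
The \emph{shadow} of a vertex $w$ is the set
\[
U(w):=\{v\in X\st \lev v\ge\lev w\text{ and }d(v,w)<4r_{\lev w}\}.
\]

By a \emph{hyperbolic graph over $Z$} we mean any graph which is quasi-isometric to the filling of $Z$. We use three well-known facts.
\begin{itemize}
\item[(F1)] Quasisymmetric spaces satisfying \eqref{cond.standard} have quasi-isometric fillings (Bonk \& Schramm \cite{BS}, Bourdon \& Pajot \cite{BP}).
\item[(F2)] The boundary of a non-elementary hyperbolic group $G$, with a normalized visual metric, satisfies \eqref{cond.standard}, and the Cayley graphs of $G$ are hyperbolic graphs over $\partial G$ (\cite{BS,BP} and Coornaert \cite{Co}).
\item[(F3)] If $Z$ satisfies \eqref{cond.standard}, then $\Cdim Z\in\{0\}\cup[1,\infty[$ (David \& Semmes \cite{DS}, Mackay \& Tyson \cite{MT}).
\end{itemize}

A \emph{chain} of level $i$ is a nonempty subset of $X_i$ which spans a connected subgraph. A function $\rho:X\to[0,\infty[$ is \emph{admissible} for a family $\Gamma$ of chains, possibly of different levels, if $\sum_{v\in\gamma}\rho(v)\ge1$ for all $\gamma\in\Gamma$. For $s>0$ the \emph{combinatorial modulus} of $\Gamma$ is
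\[
\Mod_s\Gamma:=\inf\Big\{\sum_{v\in X}\rho(v)^s\st\rho\text{ is admissible for }\Gamma\Big\}.
\]
It is monotone in $\Gamma$. It is also subadditive, as one sees by taking maxima of admissible functions.

For $o\in X_\ell$, $m\ge1$ and $0<a_1<a_2$, let $\Gamma_m(o;a_1,a_2)$ be the family of all chains of level $\ell+m$ which contain vertices $v$, $v'$ with $d(v,o)<a_1r_\ell$ and $d(v',o)\ge a_2r_\ell$. Follow a path from $v$ to $v'$ until the distance to $o$ is at least $a_2r_\ell$ for the first time. This shows that
\begin{equation}\label{eq.trim}
\text{each }\gamma\in\Gamma_m(o;a_1,a_2)\text{ contains a chain of this family lying in }\{d(\cdot,o)<a_2r_\ell+8r_{\ell+m}\}.
\end{equation}
In computing the modulus we may thus restrict ourselves to functions supported in the part of $X_{\ell+m}$ described in \eqref{eq.trim}. The infimum is attained, and by the doubling property
\[
M_s(m):=\sup_{o\in X}\Mod_s\Gamma_m(o;1,4)<\infty .
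\]
The next theorem is due to Carrasco Piaggio and, in unpublished work, to Keith and Kleiner. We use the formulation of Murugan.

\begin{theorem}[\cite{CP,Mu}]\label{thm.cp}
If $Z$ satisfies the standard conditions, then
\[
\Cdim Z=\inf\{s>0\st\liminf_{m\to\infty}M_s(m)=0\}.
\]
\end{theorem}

In \cite{Mu} two points of $Z_i$ are joined if the balls of radius $\lambda r_i$ around them meet, and the infimum does not depend on $\lambda>1$. Our adjacency relation lies between those for $\lambda=4$ and $\lambda=9$.

The vertex $o$ at which $M_s(m)$ is almost attained may depend on $m$. We need one vertex which serves for many scales at once, and we need it also at the critical exponent. The first step of the following proof is the submultiplicativity argument of Bourdon \& Kleiner \cite{BK13} and of \cite{CP}.

\begin{lemma}\label{lem.scales}
Let $Z$ satisfy the standard conditions, and let $1\le p\le\Cdim Z$. Then there is $c_0>0$ such that for every integer $k\ge2$ there exists $o\in X$ with
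\[
\Mod_p\Gamma_h(o;2,3)\ge c_0\quad\text{for all }h\in\{2,\dots,k\}.
\]
\end{lemma}

\begin{proof}
Let $N$ be such that, for every $i$, at most $N$ vertices of level $i$ lie within distance $8r_i$ of any given point.

{\bf Step 1.} We claim that for $0<s\le p$, $2\le h<m$ and $o\in X_\ell$,
\begin{equation}\label{eq.submult}
\Mod_s\Gamma_m(o;1,4)\le N^p\,M_s(m-h)\,\Mod_s\Gamma_h(o;2,3).
\end{equation}
Let $\eta$ be admissible for $\Gamma_h(o;2,3)$. For $w\in X_{\ell+h}$ let $\rho_w$ be an optimal function for $\Gamma_{m-h}(w;1,4)$. By \eqref{eq.trim}, it vanishes outside $\{d(\cdot,w)<8r_{\ell+h}\}$. In the sum $\rho:=\sum_{w\in X_{\ell+h}}\eta(w)\rho_w$, at most $N$ terms are therefore nonzero at any vertex, so that
\[
\sum_v\rho(v)^s\le N^s\sum_w\eta(w)^s\sum_v\rho_w(v)^s\le N^pM_s(m-h)\sum_w\eta(w)^s .
\]
It remains to see that $\rho$ is admissible. Let $\gamma\in\Gamma_m(o;1,4)$ and $\gamma':=\pi_{\ell+h}(\gamma)$. Adjacent vertices of $\gamma$ have images at distance at most $8r_{\ell+m}+2r_{\ell+h}\le8r_{\ell+h}$. Hence $\gamma'$ is a chain, and it belongs to $\Gamma_h(o;2,3)$. Let $w\in\gamma'$. Some vertex of $\gamma$ is at distance less than $r_{\ell+h}$ from $w$. Since the diameter of $\gamma$ exceeds $3r_\ell$, another one is at distance at least $r_\ell\ge4r_{\ell+h}$ from $w$. Thus $\gamma\in\Gamma_{m-h}(w;1,4)$, and
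\[
\sum_{v\in\gamma}\rho(v)\ge\sum_{w\in\gamma'}\eta(w)\sum_{v\in\gamma}\rho_w(v)\ge\sum_{w\in\gamma'}\eta(w)\ge1 .
\]
This proves \eqref{eq.submult}.

{\bf Step 2.} Fix $k\ge2$. By \eqref{eq.trim} and the doubling property, there is a number $N_k$, independent of $o$, such that for $2\le h\le k$ an optimal function for $\Mod_p\Gamma_h(o;2,3)$ is supported on at most $N_k$ vertices. Choose $s\in[p/2,p[$ with $N_k^{1-s/p}\le2$. By H\"older's inequality,
\begin{equation}\label{eq.holder}
\Mod_s\Gamma_h(o;2,3)\le2\,\big(\Mod_p\Gamma_h(o;2,3)\big)^{s/p}\qquad(o\in X,\ 2\le h\le k).
\end{equation}
If we had $M_s(m)\le\frac12\max_{2\le h\le k}M_s(m-h)$ for all $m>k$, then $M_s(m)$ would tend to $0$. As $s<\Cdim Z$, this is excluded by Theorem \ref{thm.cp}. So there is $m>k$ such that
\[
M_s(m-h)<2M_s(m)\qquad(2\le h\le k).
\]
In particular $M_s(m)>0$. Choose $o$ with $\Mod_s\Gamma_m(o;1,4)\ge\frac12M_s(m)$. Then \eqref{eq.submult} gives $\Mod_s\Gamma_h(o;2,3)\ge(4N^p)^{-1}$ for $2\le h\le k$. By \eqref{eq.holder}, the lemma holds with $c_0:=(8N^p)^{-2}$.
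\end{proof}

\section{Uniform spectral gaps up to the conformal dimension}\label{sec.lower}

In this section $Z$ satisfies the standard conditions \eqref{cond.standard}. The following theorem is the central result of the article.

\begin{theorem}\label{thm.lower}
Let $X$ be the filling of $Z$, and let $1\le p\le\Cdim Z$. Then there are constants $c$, $C>0$ such that for every $n\ge2$ there exist sets $\Omega\subseteq\hat\Omega\subseteq X$ with the following properties.
\begin{itemize}
\item[(a)] The set $\Omega$ has $n$ elements, its $d_X$-diameter is at most $C\log n$, and the shadows $U(w)$, $w\in\Omega$, are pairwise disjoint.
\item[(b)] The set $\hat\Omega$ is connected, and $|\hat\Omega|\le\exp(n^C)$.
\item[(c)] One has $\lambda_p(\Omega,\hat\Omega)\ge c$.
\end{itemize}
\end{theorem}

The proof is guided by a principle of Bourdon \& Kleiner \cite{BK13,BK15}: a function of finite energy cannot separate sets which are joined by curve families of large modulus at many scales. To pass from the values of a function on such a curve to its value at a vertex of $\Omega$ we need one more lemma. Related estimates in fillings appear in Lindquist \cite{Li}. It is important here that the constant depends neither on the chain nor on its level.

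\begin{lemma}\label{lem.shadow}
Let $w\in X_q$, let $h\ge q+3$, and let $\gamma\in\Gamma_{h-q}(w;1,2)$. Put $U:=\{v\in U(w)\st\lev v\le h\}$. Then, for every real function $\hat u$ on $U\cup\gamma$,
\[
\min_{v\in\gamma}|\hat u(v)-\hat u(w)|\le C\,\E_U(\hat u)^{1/p},
\]
where $C$ depends only on $p$.
\end{lemma}

\begin{proof}
Fix a path in $\gamma$ from a vertex with $d(\cdot,w)<r_q$ to a vertex with $d(\cdot,w)\ge2r_q$. For $t\in[1,2]$ let $v(t)$ be the first vertex on this path with $d(v(t),w)\ge tr_q$. Then
\[
tr_q\le d(v(t),w)<tr_q+8r_h\le3r_q .
\]
For $q\le i\le h$ put $v_i(t):=\pi_i(v(t))$. These vertices lie in $U$ and form a path which ends at $v_h(t)=v(t)$. The vertex $v_q(t)$ is equal or adjacent to $w$. Moreover, $|d(v_i(t),w)-tr_q|\le9r_i$. Hence the step function $t\mapsto v_i(t)$ takes each value on a set of Lebesgue measure at most $18\cdot2^{q-i}$, and consequently
\[
\int_1^2|\hat u(v_{i+1}(t))-\hat u(v_i(t))|^p\;\ud t\le18\cdot2^{q-i}\,\E_U(\hat u)\qquad(q\le i<h).
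\]
The triangle inequality and H\"older's inequality now give
\[
\int_1^2|\hat u(v(t))-\hat u(w)|\;\ud t\le\Big(1+\sum_{i\ge q}(18\cdot2^{q-i})^{1/p}\Big)\,\E_U(\hat u)^{1/p},
\]
and the claim follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm.lower}]
The argument has three steps.

{\bf Step 1: the set $\hat\Omega$.} Let $m$ be the smallest integer with $2^m\ge16n$. By the doubling property there is a number $K\le Cn^D$ such that, for every $\ell$, at most $K$ vertices of level $\ell+m$ lie within distance $4r_\ell$ of any given point. With $c_0$ from Lemma \ref{lem.scales}, put
\[
k:=m+2+\lceil2nK^2/c_0\rceil .
\]
Let $o$ be the vertex which that lemma provides for $k$. Write $\ell:=\lev o$ and $q:=\ell+m$, and define
\[
\hat\Omega:=\{v\in X\st d_X(v,o)\le k+1\},\qquad W:=\{w\in X_q\st d(w,o)\le4r_\ell\}.
\]
Since $k$ grows polynomially in $n$ and $X$ has bounded degree, (b) holds. By \eqref{eq.distance}, $\hat\Omega$ contains every vertex $v$ with $\ell\le\lev v\le\ell+k$ and $d(v,o)\le7r_\ell$. In particular, for $w\in W$ it contains all vertices of $U(w)$ of level at most $\ell+k$.

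Let $\cC$ be the finite family of all chains which belong to $\Gamma_h(o;2,3)$ for some $h\in\{m+3,\dots,k\}$ and which lie in $\{d(\cdot,o)<4r_\ell\}$. These chains are contained in $\hat\Omega$, and their levels lie between $q+3$ and $\ell+k$. If $\rho$ is admissible for $\cC$, then by \eqref{eq.trim} its restriction to $X_{\ell+h}$ is admissible for $\Gamma_h(o;2,3)$, for each such $h$. Summing over the levels we obtain
\begin{equation}\label{eq.large}
\Mod_p\cC\ge c_0(k-m-2)\ge2nK^2 .
\end{equation}

{\bf Step 2: the set $\Omega$.} For $w$, $w'\in W$ let $\cC(w,w')$ be the family of those chains in $\cC$ which contain a vertex at distance less than $r_q$ from $w$ and a vertex at distance less than $r_q$ from $w'$. Call the pair $(w,w')$ \emph{weak} if $\Mod_p\cC(w,w')<n$. By subadditivity, the union of the families $\cC(w,w')$ over all weak pairs has modulus at most $nK^2$. In view of \eqref{eq.large}, some chain $\gamma_0\in\cC$ lies outside this union.

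The chain $\gamma_0$ contains a path along which $d(\cdot,o)$ passes from a value below $2r_\ell$ to a value of at least $3r_\ell$, in steps of size at most $8r_{q+3}=r_q$. Since $16nr_q\le r_\ell$, we find vertices $v_1,\dots,v_n\in\gamma_0$ with
\[
0\le d(v_\mu,o)-(2r_\ell+16\mu r_q)<r_q\qquad(1\le\mu\le n).
\]
Put $w_\mu:=\pi_q(v_\mu)$ and $\Omega:=\{w_1,\dots,w_n\}$. Then $\Omega\subseteq W$, and
\begin{equation}\label{eq.separated}
d(w_\mu,w_{\mu'})>13r_q\qquad(\mu\ne\mu').
\end{equation}
So $|\Omega|=n$ and the shadows are pairwise disjoint. By \eqref{eq.distance}, the $d_X$-diameter of $\Omega$ is at most $2(m+1)$. This proves (a). Moreover, $\gamma_0\in\cC(w,w')$ for all $w$, $w'\in\Omega$. By the choice of $\gamma_0$, none of these pairs is weak:
\begin{equation}\label{eq.strong}
\Mod_p\cC(w,w')\ge n\qquad(w,w'\in\Omega).
\end{equation}

{\bf Step 3: the spectral gap.} Let $\hat u:\hat\Omega\to\R$. Write $E:=\E_{\hat\Omega}(\hat u)$ and $E_w:=\E_{U(w)\cap\hat\Omega}(\hat u)$. By (a), $\sum_{w\in\Omega}E_w\le E$. Hence there is $w'\in\Omega$ with $E_{w'}\le E/n$. Define
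\[
\rho(v):=\max\{|\hat u(v)-\hat u(v')|\st v'\in\hat\Omega,\ v'\sim v\}\qquad(v\in\hat\Omega),
\]
and $\rho:=0$ outside $\hat\Omega$. Then $\sum_v\rho(v)^p\le2E$.

Let $w\in\Omega\setminus\{w'\}$, and choose $\gamma\in\cC(w,w')$ for which $L:=\sum_{v\in\gamma}\rho(v)$ is minimal. If $L>0$, then $\rho/L$ is admissible for $\cC(w,w')$. By \eqref{eq.strong} we have in any case $L^p\le2E/n$. Since $\gamma$ is connected, the oscillation of $\hat u$ on $\gamma$ is at most $L$. By \eqref{eq.separated}, Lemma \ref{lem.shadow} applies to $\gamma$ both at $w$ and at $w'$, and by Step 1 the corresponding sets $U$ are contained in $\hat\Omega$. Therefore
\[
|\hat u(w)-\hat u(w')|\le CE_w^{1/p}+L+CE_{w'}^{1/p}\le CE_w^{1/p}+C(E/n)^{1/p}.
\]
Taking $p$-th powers and summing over $w$, we arrive at
\[
\sum_{w\in\Omega}|\hat u(w)-\hat u(w')|^p\le C\sum_{w\in\Omega}E_w+CE\le CE .
\]
By \eqref{eq.gap}, this is (c).
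\end{proof}

\begin{corollary}\label{cor.lower}
Let $X$ be a hyperbolic graph over $Z$, and let $1\le p\le\Cdim Z$. Then for every $n\ge2$ there is a set $\Omega\subseteq X$ of $n$ vertices, of $d_X$-diameter at most $C\log n$, such that $\lambda_p(\Omega,X)\ge c$. In particular, $\inf_n\sigma_X^p(n)>0$.
\end{corollary}

\begin{proof}
A quasi-isometry $F$ from the filling to $X$ is regular, say with constant $\kappa$. Apply Theorem \ref{thm.lower} with $\kappa n$ in place of $n$, take $n$ points in the image under $F$ of the resulting set, and use Lemma \ref{lem.transfer}.
\end{proof}

\section{Small spectral gaps above the conformal dimension}\label{sec.upper}

The estimate in this section is in essence the upper bound of Hume, Mackay \& Tessera \cite{HMT20,HMT22}. We include a proof because we need the energy of the test function on the whole graph.

\begin{theorem}\label{thm.upper}
Let $Z$ satisfy the standard conditions, let $X$ be a hyperbolic graph over $Z$, and let $p\in[1,\infty[$ satisfy $p>\Cdim Z$. Then $\sigma_X^p(n)\le C/n$ for all $n\ge2$.
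\end{theorem}

\begin{proof}
By Lemma \ref{lem.transfer} the assertion is invariant under quasi-isometries, and it suffices to prove it for large $n$. By (F1) we may thus assume that $Z$ is Ahlfors $D$-regular for some $D<p$ and that $X$ is its filling. We equip $X$ with the metric
\[
\varrho(v,v'):=\max\{d(v,v'),\,|r_{\lev v}-r_{\lev v'}|\}
\]
and denote its closed balls by $B(o,R)$. As a subset of $Z\times[0,1]$, the space $(X,\varrho)$ is doubling. So there is $N$ such that every ball of radius $2R$ is covered by $N$ balls of radius $R/2$.

Let $|\Omega|=n\ge4N$. Let $R$ be the smallest integer power of $2$ for which some ball $B(o,R)$ contains at least $n/(2N)$ points of $\Omega$. It exists because $n/(2N)\ge2$ and $\Omega$ is finite. By minimality, $B(o,2R)$ contains at most $n/2$ points of $\Omega$. The function
\[
\hat u(v):=\min\{1,\,(2-\varrho(v,o)/R)^+\}
\]
therefore equals $1$ at $n/(2N)$ or more points of $\Omega$, and it vanishes at $n/2$ or more of them. Hence
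\[
\min_{a\in\R}\sum_{w\in\Omega}|\hat u(w)-a|^p\ge2^{-p}\,\frac n{2N}.
\]

Every vertex other than $o$ has $\varrho$-distance at least $r_{\lev o}/2$ from $o$, so $r_{\lev o}\le2R$. An edge on which $\hat u$ is not constant has an endpoint $v\in B(o,2R)$. If $v$ has level $i$, then $r_i\le4R$, and $\hat u$ changes by at most $8r_i/R$ along the edge. The ball $B(o,2R)$ contains at most $C(4R/r_i)^D$ vertices of level $i$. Since $p>D$,
\[
\E_X(\hat u)\le C\sum_{i:\ r_i\le4R}(r_i/R)^{p-D}\le C .
\]
By \eqref{eq.gap}, $\lambda_p(\Omega,X)\le C/n$.
\end{proof}

\section{Regular maps, subgroups and critical exponents}\label{sec.mono}

\subsection{Monotonicity of the conformal dimension}

Corollary \ref{cor.lower} and Theorem \ref{thm.upper} express the conformal dimension in terms of $\sigma_X^p$. The question from the introduction is now quickly answered.

\begin{theorem}\label{thm.mono}
Let $Z$ and $Z'$ satisfy the standard conditions, and let $X$ and $X'$ be hyperbolic graphs over $Z$ and $Z'$, respectively. If there is a regular map $X\to X'$, then
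\[
\Cdim Z\le\Cdim Z' .
\]
\end{theorem}

\begin{proof}
By (F3) we may assume that $p:=\Cdim Z\ge1$. By Corollary \ref{cor.lower} and \eqref{eq.transfer}, $\inf_n\sigma^p_{X'}(n)>0$. By Theorem \ref{thm.upper}, this is impossible if $p>\Cdim Z'$.
\end{proof}

Together with (F2) this gives the following statement.

\begin{corollary}[\bf Hyperbolic groups]\label{cor.groups}
Let $H$ and $G$ be non-elementary hyperbolic groups. If $H$ coarsely embeds into $G$, and in particular if $H$ is isomorphic to a subgroup of $G$, then $\Cdim\partial H\le\Cdim\partial G$.
\end{corollary}

\subsection{Isometric actions on CAT$(-1)$ spaces}

In this subsection the target space need not have bounded geometry, so that Theorem \ref{thm.upper} is not available. We use instead that the sets in Corollary \ref{cor.lower} have logarithmic diameter.

\begin{theorem}\label{thm.series}
Let a non-elementary hyperbolic group $G$ act by isometries on a CAT$(-1)$ space $(Y,d_Y)$, let $y\in Y$, and let $Q:=\Cdim\partial G$. Then
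\[
\sum_{g\in G}e^{-Q\,d_Y(y,gy)}=\infty .
\]
In particular, the critical exponent of the action is at least $\Cdim\partial G$.
\end{theorem}

We write $(x|x')_b:=\frac12(d_Y(b,x)+d_Y(b,x')-d_Y(x,x'))$ for the Gromov product and $K_b(x,x'):=e^{-(x|x')_b}$. By Nica \& \v{S}pakula \cite{NS}, CAT$(-1)$ spaces are strongly hyperbolic, which means that
\begin{equation}\label{eq.strong.hyp}
K_b(x,x'')\le K_b(x,x')+K_b(x',x'')\qquad(b,x,x',x''\in Y).
\end{equation}
The observation that a convergent Poincar\'e series produces functions of finite energy on the group was used by Bourdon, Martin \& Valette \cite{BMV}.

\begin{proof}[\bf Proof of Theorem \ref{thm.series}]
The claim is trivial if $Q=0$. By (F3) we may assume that $p:=Q\ge1$. Suppose that the series converges. Let $X$ be the Cayley graph with the edges $\{g,gs\}$, where $s$ runs through a finite symmetric generating set, and put $L:=\max_sd_Y(y,sy)$. For large $n$ let $\Omega\subseteq G$ be as in Corollary \ref{cor.lower}, and let $T$ be its $d_X$-diameter, so that $1\le T\le C\log n$.

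{\bf Step 1: a base point.} Choose $b\in Y$ at which the function $x\mapsto\sum_{w\in\Omega}d_Y(x,wy)$ exceeds its infimum by at most $n$. We claim that
\begin{equation}\label{eq.barycentre}
|\{w\in\Omega\st K_b(wy,z)\ge e^{-5}\}|\ge n/4\quad\text{for every }z\in Y .
\end{equation}
Otherwise, for some $z$, more than $3n/4$ elements $w\in\Omega$ satisfy $(wy|z)_b>5$. Then $d_Y(b,z)>5$. Let $b'$ be the point on the geodesic from $b$ to $z$ with $d_Y(b,b')=5$, so that $(z|b')_b=5$. For the elements $w$ just mentioned, \eqref{eq.strong.hyp} gives $(wy|b')_b\ge5-\log2$, and therefore
\[
d_Y(b',wy)=d_Y(b,wy)+5-2(wy|b')_b\le d_Y(b,wy)-\tfrac72 .
\]
For the remaining elements the distance grows by at most $5$. Passing from $b$ to $b'$ thus lowers the sum by at least $(\frac34\cdot\frac72-\frac54)n>n$. This contradicts the choice of $b$.

{\bf Step 2: the Poincar\'e series at the base point.} Put $\theta(g):=e^{-d_Y(b,gy)}=K_b(gy,gy)$. If $g\sim g'$, then $d_Y(gy,g'y)\le L$, and hence
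\begin{equation}\label{eq.edge}
K_b(gy,g'y)\le e^L\theta(g).
\end{equation}
By \eqref{eq.strong.hyp}, every path $g_0,\dots,g_m$ in $X$ with $0\le m\le T$ satisfies
\begin{equation}\label{eq.path}
K_b(g_0y,g_my)\le e^LT\max_{0\le i\le m}\theta(g_i).
\end{equation}
By \eqref{eq.barycentre} there are $w$, $w'\in\Omega$ with $K_b(wy,w'y)\ge e^{-5}$. Applying \eqref{eq.path} to a shortest path between them, we find $g_*\in G$ with $\theta(g_*)\ge e^{-5-L}/T$. The triangle inequality gives $\theta(g)\le e^{-d_Y(g_*y,gy)}/\theta(g_*)$. Since the series converges,
\begin{equation}\label{eq.theta}
\sum_{g\in G}\theta(g)^p\le CT^p\sum_{g\in G}e^{-p\,d_Y(y,g_*^{-1}gy)}\le CT^p .
\end{equation}

{\bf Step 3: a test function.} Let $A:=\{g\in G\st\theta(g)>e^{-6-L}/T\}$. By \eqref{eq.theta}, $|A|\le CT^{2p}$, which is at most $n/2$ for large $n$. Fix $w_0\in\Omega$. From each $w\in\Omega\setminus A$ follow a shortest path towards $w_0$. Stop at the last vertex before the path first enters $A$, or at $w_0$ if it avoids $A$, and call this vertex $g(w)$. By \eqref{eq.path}, $K_b(wy,g(w)y)\le e^{-6}$. Since $g(w)$ is equal to $w_0$ or adjacent to $A$, it takes at most $CT^{2p}$ values. Hence there is $z\in Y$ such that
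\begin{equation}\label{eq.cluster}
|\{w\in\Omega\st K_b(wy,z)\le e^{-6}\}|\ge c\,nT^{-2p}.
\end{equation}
Let $\hat u(g):=K_b(gy,z)$. By \eqref{eq.strong.hyp} and \eqref{eq.edge}, $|\hat u(g)-\hat u(g')|\le e^L\theta(g)$ whenever $g\sim g'$. So $\E_X(\hat u)\le CT^p$ by \eqref{eq.theta}. On the other hand, \eqref{eq.barycentre} and \eqref{eq.cluster} imply
\[
\min_{a\in\R}\sum_{w\in\Omega}|\hat u(w)-a|^p\ge c\,nT^{-2p}.
\]
Since $\lambda_p(\Omega,X)\ge c$, it follows that $n\le CT^{3p}\le C(\log n)^{3p}$. This is false for large $n$.
\end{proof}

\section{Poincar\'e profiles}\label{sec.profile}

We now return to the case $\Omega=\hat\Omega$, in which there is no exterior condition. Part (a) of the following theorem is known from \cite{HMT20,HMT22}, and part (b) is new.

\begin{theorem}\label{thm.profile}
Let $Z$ satisfy the standard conditions, let $X$ be a hyperbolic graph over $Z$, and let $p\in[1,\infty[$.
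\begin{itemize}
\item[(a)] If $p>\Cdim Z$, then $c\,r^{1-1/p}\le\Lambda_X^p(r)\le C\,r^{1-1/p}$ for all large $r$.
\item[(b)] If $p\le\Cdim Z$, then there is $\varepsilon>0$ such that $\Lambda^p_X(r)\ge c\,r^{1-1/p}(\log r)^\varepsilon$ for all large $r$.
\end{itemize}
In particular, $p_\Lambda(X)=\max\{\Cdim Z,1\}$.
\end{theorem}

To remove the exterior condition, we attach to each vertex of $\Omega$ a tree which is so large that $\hat\Omega$ becomes negligible for the counting measure. The next lemma is a variant of the estimate for binary trees in \cite{HMT20}.

\begin{lemma}\label{lem.tree}
Let $X$ be the filling of $Z$. There is an integer $\tau\ge1$ such that for every $w\in X$ and $m\ge1$ there is a set $T_m(w)\subseteq U(w)$ with $w\in T_m(w)$, $2^m\le|T_m(w)|\le2\tau2^m$, and
\begin{equation}\label{eq.tree}
\sum_{v\in T_m(w)}|u(v)-u(w)|^p\le C\,2^m\,\E_{T_m(w)}(u)\quad\text{for every }u:T_m(w)\to\R .
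\end{equation}
\end{lemma}

\begin{proof}
Let $\beta$ be the constant of uniform perfectness, and choose $\tau$ with $20\cdot2^{-\tau}\le\beta$. For a vertex $x=(z,i)$ choose $z'\in Z$ with $10r_{i+\tau}\le d(z,z')\le r_i/2$. We call $\pi_{i+\tau}(z)$ and $\pi_{i+\tau}(z')$ the \emph{children} of $x$. They lie within distance $r_i$ of $x$, and their mutual distance exceeds $8r_{i+\tau}$. Hence their shadows are disjoint and contained in $U(x)$. The \emph{branch} of a child $v$ is the path
\[
v,\ \pi_{i+\tau-1}(v),\ \dots,\ \pi_{i+1}(v),\ x .
\]
It has $\tau$ edges and lies in $U(x)$.

Let $G_0:=\{w\}$, and let $G_\nu$ be the set of children of vertices in $G_{\nu-1}$. By induction, $G_\nu$ consists of $2^\nu$ vertices with pairwise disjoint shadows inside $U(w)$. Let $T_m(w)$ be the union of the branches of all vertices in $G_1\cup\dots\cup G_m$. This set has the stated size.

Write $E:=\E_{T_m(w)}(u)$, and let $\omega(v)$ be the oscillation of $u$ on the branch of $v$. An edge lies on the branches of at most two vertices of $G_\nu$, so $\sum_{v\in G_\nu}\omega(v)^p\le2\tau^{p-1}E$. For $v\in G_\nu$ and $\mu\le\nu$ let $v^{(\mu)}\in G_\mu$ be the ancestor of $v$, and put $S(v):=\sum_{\mu=1}^\nu\omega(v^{(\mu)})$. Then $|u-u(w)|\le S(v)$ on the branch of $v$. By Minkowski's inequality,
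\[
\Big(\sum_{v\in G_\nu}S(v)^p\Big)^{1/p}\le\sum_{\mu=1}^\nu\big(2^{\nu-\mu}\cdot2\tau^{p-1}E\big)^{1/p}\le C(2^\nu E)^{1/p}.
\]
Each branch has $\tau+1$ vertices. Summing the $p$-th powers over $1\le\nu\le m$ therefore gives \eqref{eq.tree}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm.profile}]
Since $\lambda_p(V,V)\le\lambda_p(V,X)$ for every finite $V$, the upper bound in (a) follows from Theorem \ref{thm.upper}. For $p=1$ the lower bound in (a) is obtained from a single edge. All other lower bounds tend to infinity with $r$, so by \eqref{eq.transfer.profile} it suffices to prove them for the filling. Lemma \ref{lem.tree} gives $\lambda_p(T_m(w),T_m(w))\ge c\,2^{-m}$. Taking the largest $m$ with $2\tau2^m\le r$ completes the proof of (a).

For (b), denote by $A$ the constant $C$ from Theorem \ref{thm.lower}. Let $r$ be large, put $n:=\lfloor(\log r)^{1/(2A)}\rfloor$, and let $\Omega\subseteq\hat\Omega$ be the sets given by that theorem. Let $m$ be the largest integer with $3\tau n2^m\le r$. For large $r$,
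\begin{equation}\label{eq.negligible}
|\hat\Omega|^p\le\exp\big(p\sqrt{\log r}\,\big)\le2^m .
\end{equation}
Define
\[
V:=\hat\Omega\cup\bigcup_{w\in\Omega}T_m(w).
\]
The sets $T_m(w)$, $w\in\Omega$, lie in disjoint shadows. Hence
\[
\frac r{6\tau}\le n2^m\le|V|\le3\tau n2^m\le r .
\]

Let $u:V\to\R$ and $E:=\E_V(u)$. By Theorem \ref{thm.lower} (c), there is $a\in\R$ with $\sum_{w\in\Omega}|u(w)-a|^p\le CE$. Since $\hat\Omega$ is connected, H\"older's inequality along a path to $\Omega$ shows that $|u(v)-a|^p\le C|\hat\Omega|^{p-1}E$ for $v\in\hat\Omega$. Together with \eqref{eq.tree} and \eqref{eq.negligible} this gives
\[
\sum_{v\in V}|u(v)-a|^p\le C|\hat\Omega|^pE+C\,2^m\sum_{w\in\Omega}\Big(|u(w)-a|^p+\E_{T_m(w)}(u)\Big)\le C\,2^mE .
\]
Thus $\lambda_p(V,V)\ge c\,2^{-m}$, and
\[
\Lambda_X^p(r)\ge c\,n2^m\,2^{-m/p}=c\,(n2^m)^{1-1/p}\,n^{1/p}\ge c\,r^{1-1/p}(\log r)^{1/(2Ap)} .
\]
This is (b).
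\end{proof}

\section{Examples and Remarks}\label{sec.examples}

\subsection{Groups and homogeneous spaces}

\begin{example}[\bf Discrete groups of isometries of real hyperbolic space]
Let a non-elementary hyperbolic group $G$ be isomorphic to a discrete group of isometries of $\mathbb H^N$ with critical exponent $\delta$. By Theorem \ref{thm.series},
\[
\Cdim\partial G\le\delta\le N-1 .
\]
The discrete group may contain parabolic elements, and it may be geometrically infinite. For uniform lattices both inequalities are equalities, so the exponent in Theorem \ref{thm.series} is optimal.
\end{example}

\begin{example}[\bf Heintze groups]
Let $\mathcal N$ be a simply connected nilpotent Lie group, and let $\alpha$ be a derivation of its Lie algebra whose eigenvalues have real parts $0<\mu_1\le\dots\le\mu_N$. The Heintze group $\mathcal N\rtimes_\alpha\R$ is quasi-isometric to the filling of its boundary. This boundary has conformal dimension $(\mu_1+\dots+\mu_N)/\mu_1$ (Pansu \cite{Pa}, Carrasco Piaggio \cite{CP17}). By Theorems \ref{thm.mono} and \ref{thm.profile}, this number equals $p_\Lambda$ and is monotone under coarse embeddings between Heintze groups. In contrast to \cite{HM}, $\mathcal N$ need not be abelian and $\alpha$ need not be diagonalizable.
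\end{example}

\begin{remark}
For $\mathbb H^{Q+1}$ one has $\Lambda^Q(r)\simeq r^{1-1/Q}(\log r)^{1/Q}$ by \cite{HMT20}. At $p=\Cdim Z$, the power of $\log r$ in Theorem \ref{thm.profile} (b) therefore cannot be replaced by a power of $r$. We do not know whether this replacement is possible for every hyperbolic group when $p<\Cdim\partial G$.
\end{remark}

\subsection{The parabolic problem}

\begin{example}[\bf Convergence to equilibrium]
Let $X$ be a Cayley graph of a non-elementary hyperbolic group $G$, let $\Omega\subseteq X$ be finite, and let $p=2$. The $j$-subgradient of $\frac12\E_X$ is a symmetric operator on $\ell^2(\Omega)$. Its kernel consists of the constants, and its smallest positive eigenvalue is $\lambda_2(\Omega,X)$. The semigroup with Neumann exterior conditions from \cite{CW} thus converges to the mean value at the exponential rate $\lambda_2(\Omega,X)$. By \eqref{eq.dichotomy}, there are arbitrarily large sets $\Omega$ with a common positive rate if and only if $\Cdim\partial G\ge2$. If $\Cdim\partial G<2$, then the relaxation time on every $\Omega$ is at least $c\,|\Omega|$.
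\end{example}

\end{document}
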